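\documentclass[11pt, leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\ov}{\overline}

\begin{document}

\title[A numerical criterion for complex Hessian equations]{A numerical criterion for complex Hessian and Hessian quotient equations on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize, by intersection numbers with subvarieties, the classes on a compact K\"ahler manifold in which the complex $k$-Hessian equation can be solved. We then prove Sz\'ekelyhidi's conjecture on the solvability of the complex Hessian quotient equations, for all orders of the two operators. Neither projectivity nor a uniform lower bound for the intersection numbers is assumed. We also show that a class on the boundary of the solvable region has an analytic null locus. The main tool is a nonlinear integration by parts inequality for hyperbolic polynomials.
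\end{abstract}

\section{Introduction and statements of the main results}
This paper extends the numerical characterization of the K\"ahler cone to Hessian operators of lower order. We first describe what is known for operators of top order.

Throughout, $(X,\om)$ is a compact connected K\"ahler manifold of dimension $n$, and $dd^c=i\p\bar\p$. The letters $\alpha$ and $\chi$ denote smooth closed real $(1,1)$-forms. A {\it subvariety} is a nonempty irreducible closed analytic subset of $X$, possibly $X$ itself.

\subsection{Equations of Monge-Amp\`ere type}
Demailly and P\u{a}un \cite{DP} proved that $[\alpha]$ is a K\"ahler class if and only if $\int_V(\alpha+t\om)^{\dim V}>0$ for all $t\geq0$ and all subvarieties $V$ of positive dimension. By Yau's theorem, these are the classes in which the complex Monge-Amp\`ere equation is solvable. Collins and Tosatti \cite{CT} studied the subvarieties on which a nef class has zero volume, and showed that their union is analytic.

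Lejmi and Sz\'ekelyhidi \cite{LS} conjectured a similar criterion for the $J$-equation $\beta^n=c\,\beta^{n-1}\wedge\om$. It was proved for toric manifolds by Collins and Sz\'ekelyhidi \cite{CS}, under a uniform positivity hypothesis by G.~Chen \cite{Chen}, and in general by Song \cite{Song}. Datar and Pingali \cite{DaP} treated generalized Monge-Amp\`ere equations on projective manifolds, and Fang and Ma \cite{FM} treated a wider class on K\"ahler manifolds. In all these equations the leading term is $\beta^n$ and the solutions are K\"ahler forms.

\subsection{The complex $k$-Hessian equation}
Let $1\leq k\leq n$. Let $\sigma_j$ be the $j$-th elementary symmetric function, with $\sigma_0=1$ and $\sigma_j=0$ for $j<0$. The G\r{a}rding cone is
$$\Gamma_k=\{\lambda:\ \sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\}.$$
We apply symmetric functions to a real $(1,1)$-form $\beta$ through its eigenvalues with respect to $\om$. Thus, in dimension $d$,
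\begin{equation}\label{forms}
\sigma_j(\beta)\,\om^d=\binom dj\beta^j\wedge\om^{d-j}.
\end{equation}
The form $\beta$ is {\it $k$-positive} if its eigenvalues lie in $\Gamma_k$ at every point.

Dinew and Ko{\l}odziej \cite{DK}, using the second order estimate of Hou, Ma and Wu \cite{HMW}, solved the $k$-Hessian equation for K\"ahler classes. By Sz\'ekelyhidi \cite{Sz}, it can be solved in every class that contains a $k$-positive form. Our first theorem determines these classes.

\begin{thm}[A numerical criterion for the $k$-Hessian equation]\label{thmH}
The following are equivalent.
\begin{enumerate}
\item[(i)] The class $[\alpha]$ contains a smooth $k$-positive form.
\item[(ii)] For each smooth $f>0$ there are a constant $a>0$ and a smooth $k$-positive $\beta\in[\alpha]$ with $\sigma_k(\beta)=af$.
\item[(iii)] For every subvariety $V$ of codimension $p<k$ and every $t\geq 0$,
$$\int_V(\alpha+t\om)^{k-p}\wedge\om^{n-k}>0.$$
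\end{enumerate}
\end{thm}

\subsection{Hessian quotient equations}
Fix constants $c_0,\dots,c_{k-1}\geq0$, and put
$$P=\sigma_k-\sum_{l=0}^{k-1}c_l\sigma_l.$$
For a subvariety $V$ of codimension $p<k$, define
\begin{equation}\label{IV}
I_V(\alpha)=\int_V\Big[\binom{n-p}{n-k}\alpha^{k-p}\wedge\om^{n-k}-\sum_{l=p}^{k-1}c_l\binom{n-p}{n-l}\alpha^{l-p}\wedge\om^{n-l}\Big].
\end{equation}
This number depends only on the classes $[\alpha]$ and $[\om]$.

\begin{thm}[A numerical criterion for Hessian quotient equations]\label{thmQ}
Assume that $k\geq2$ and that some $c_l$ is positive. Let $\chi$ be $k$-positive with $I_X(\chi)=0$. The following are equivalent.
\begin{enumerate}
\item[(i)] There is a smooth $k$-positive $\beta\in[\chi]$ with $P(\beta)=0$.
\item[(ii)] There is a smooth $k$-positive form in $[\chi]$ whose eigenvalues satisfy $\p P/\p\lambda_i>0$ for all $i$, at every point.
\item[(iii)] $I_V(\chi)>0$ for every subvariety $V$ of codimension $p$ with $1\leq p<k$.
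\end{enumerate}
\end{thm}

When only one $c_l$ is nonzero, (i) is the Hessian quotient equation
$$\beta^l\wedge\om^{n-l}=c\,\beta^k\wedge\om^{n-k}.$$
In this case the inequalities in (iii) with $p>l$ hold automatically, and the others read
$$\int_V\Big[c\,\frac{k!}{(k-p)!}\chi^{k-p}\wedge\om^{n-k}-\frac{l!}{(l-p)!}\chi^{l-p}\wedge\om^{n-l}\Big]>0,\qquad 1\leq p\leq l.$$
Sz\'ekelyhidi \cite{Sz} proved the equivalence of (i) and (ii) for this equation, and conjectured their equivalence with (iii). Theorem \ref{thmQ} proves his conjecture. The two theorems have the following immediate consequence.

\begin{cor}
The existence of a $k$-positive form in a given class, and of a $k$-positive solution of $P(\beta)=0$ in that class, depend on $\om$ only through its K\"ahler class.
\end{cor}

The case $k=n$ of both theorems is contained in the works quoted above. For $k<n$, Murakami \cite{Mu} proved criteria of this kind under Calabi symmetry and proposed a numerical criterion for the $k$-Hessian equation. We also recall a recent preprint of Chen, Nie and Xu \cite{CNX} that treats projective manifolds under a uniform positivity hypothesis. We quote it from memory and do not use it. We claim no priority for Theorem \ref{thmH} when $k\leq 2$. The point of the present results is that they hold for every $k$, on every compact K\"ahler manifold, and with no uniformity in $V$.

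\subsection{The null locus}
Let $\cC(P)=\{\lambda\in\Gamma_k: P(\lambda)>0\}$. Let $\cK\subset H^{1,1}(X,\R)$ be the open set of classes containing a smooth form with eigenvalues in $\cC(P)$ everywhere. A subvariety $V$ of codimension less than $k$ is {\it null} for $[\alpha]$ if $I_V(\alpha)=0$.

\begin{thm}[Analyticity of the null locus]\label{thmN}
Let $[\alpha]\in\ov\cK$. The union of the null subvarieties of $[\alpha]$ is the union of finitely many of them. It is empty if and only if $[\alpha]\in\cK$.
\end{thm}

Let us outline the proofs. The main step resembles the method used by Le \cite{Le} for the real Hessian eigenvalue. A pointwise inequality, coming from G\r{a}rding's theory of hyperbolic polynomials, is integrated with the help of the divergence structure of $\sigma_k$. The result is a nonlinear integration by parts inequality. In our setting the pointwise inequality says that a $k$-positive form stays in $\ov{\Gamma_k}$ after subtracting $g\om$, where
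$$g=\frac{\sigma_k}{(n-k+1)\sigma_{k-1}}.$$
The divergence structure makes the integrals of the numerator and the denominator cohomological. For any probability density $f$, this leads to a form with $\int gf$ bounded below by a ratio of intersection numbers. Duality then gives one current with a constant margin $g$. For $k=n$, this use of the Cauchy-Schwarz inequality is due to Chiose \cite{Chi} and Popovici \cite{Po}, and the duality goes back to Lamari \cite{La}.

For $k<n$, a $k$-positive current has no lower bound, so Siu's theorem does not apply to it. We therefore solve our equations on the product of the manifold with a flat torus, and give the torus directions a large constant eigenvalue $L$. The operator on the base is then a perturbation of $\sigma_k$ of top order, and its admissible forms are bounded below. The margin does not degenerate as $L\to\infty$. Our recollection is that \cite{CNX} also passes to polynomials of top order. The remaining steps are the induction on subvarieties of \cite{DP} and the gluing technique of B{\l}ocki and Ko{\l}odziej \cite{BK}, as adapted to subsolutions by G.~Chen \cite{Chen}.

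Section \ref{hyp} collects the algebra. Section \ref{ibp} proves the integration by parts inequality, and Section \ref{cur} uses it to construct currents. These are regularized in Section \ref{glue}. The main theorems are proved in Section \ref{proofs}.

\section{Hyperbolic polynomials and their cones}\label{hyp}
We use the following standard facts; see \cite{Ga, CNS, Sp}. The cone $\Gamma_m\subset\R^d$ is convex and contains the positive orthant. Deleting an entry maps $\Gamma_m$ into $\Gamma_{m-1}$. On $\Gamma_m$, Maclaurin's inequalities hold, and for $0\leq l<m$ the function $(\sigma_m/\sigma_l)^{1/(m-l)}$ is concave with positive partial derivatives. The polynomial $\sigma_m$ is hyperbolic with respect to each point of $\Gamma_m$.

A set $W\subset\R^d$ is {\it elliptic} if it is nonempty, open, convex and symmetric, and $W+[0,\infty)^d\subset W$. We write $\beta\in W$ if the eigenvalues of the Hermitian form $\beta$ lie in $W$. The set of such forms is convex and is stable under adding semipositive forms. The same is true for $\ov W$. We put $\one=(1,\dots,1)$.

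Consider a polynomial in $d$ variables of the form
\begin{equation}\label{Q}
Q=\sigma_m-R,\qquad R=\sum_{l<m}b_l\sigma_l,\qquad b_l\geq0,\quad 1\leq m\leq d.
\end{equation}
Let $\cC(Q)=\{\lambda\in\Gamma_m: Q>0\}$. For an integer $j$, let $Q_{[j]}$ and $R_{[j]}$ be the polynomials in $d+j$ variables obtained by replacing each $\sigma_i$ by $\sigma_{i+j}$. If $m+j\leq0$, we set $\cC(Q_{[j]})=\R^{d+j}$. The derivative $\p_iQ$ is $Q_{[-1]}$ evaluated on the variables other than $\lambda_i$. By (\ref{forms}), for $V$ of codimension $p$,
$$I_V(\alpha)=\int_VP_{[-p]}(\alpha|_V)\,\om^{n-p}.$$

\begin{lem}\label{cones}
Let $Q$ be as in (\ref{Q}), and let $H\subset\mathbb C^d$ be a subspace of codimension $p$.
\begin{enumerate}
\item[(i)] $\cC(Q)$ is elliptic, and $\cC(Q)+\Gamma_m\subset\cC(Q)$.
\item[(ii)] If $\beta\in\cC(Q)$, then $\beta|_H\in\cC(Q_{[-p]})$.
\item[(iii)] If $\beta|_H\in\cC(Q_{[-p]})$ and $B\geq0$ has kernel $H$, then $\beta+sB\in\cC(Q)$ for large $s$.
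\item[(iv)] If $\lambda\in\ov{\cC(Q)}$ and $s\geq0$, then $Q(\lambda+s\one)\geq s^m$.
\item[(v)] If $R\not\equiv0$, then $\ov{\cC(Q)}$ is contained in the elliptic set
$$U(Q)=\{\lambda\in\Gamma_m:\ \p_iQ(\lambda)>0\text{ for all }i\}.$$
\end{enumerate}
\end{lem}
\begin{proof}
(i) Each $\sigma_l/\sigma_m$ is log-convex and strictly decreasing in each variable on $\Gamma_m$. Hence $\cC(Q)=\{R/\sigma_m<1\}$ is elliptic. It contains all large multiples of each point of $\Gamma_m$. By convexity, it is stable under adding such a point.

(ii) It suffices to take $p=1$. As $\lambda_i\to\infty$, the quotient $R/\sigma_m$ decreases to $R_{[-1]}/\sigma_{m-1}$, evaluated on the other variables. So deleting an entry maps $\cC(Q)$ into $\cC(Q_{[-1]})$. By interlacing, the eigenvalues of $\beta|_H$ dominate those of $\beta$ with the largest one deleted.

(iii) If $\mu\in\cC(Q_{[-1]})$, then $(\mu,L)\in\cC(Q)$ for large $L$, since $\sigma_j(\mu,L)=L\sigma_{j-1}(\mu)+\sigma_j(\mu)$. We iterate this $p$ times. As $s\to\infty$, $p$ eigenvalues of $\beta+sB$ tend to infinity and the others tend to those of $\beta|_H$. The claim follows from (i).

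(iv) By (ii), all Taylor coefficients of $s\mapsto Q(\lambda+s\one)$ are nonnegative. The last one is $\binom dm$.

(v) Suppose $b_l>0$. On $\cC(Q)$ we have $\sigma_m>b_l\sigma_l\geq c\,\sigma_m^{l/m}$, so $\sigma_m$ is bounded below by a positive constant. Thus $\ov{\cC(Q)}\subset\Gamma_m$. The decrease in the proof of (ii) is now strict, which gives the inclusion. The set $U(Q)$ is elliptic because it consists of those $\lambda\in\Gamma_m$ that lie in $\cC(Q_{[-1]})$ after any one entry is deleted.
\end{proof}

The next lemma is the pointwise inequality on which the paper rests.

\begin{lem}[A G\r{a}rding type inequality]\label{garding}
Let $\mu\in\cC(Q)$ and $0\neq y\in[0,\infty)^d$. Then
$$\mu-\frac{Q(\mu)}{y\cdot\nabla\sigma_m(\mu)}\,y\in\ov{\cC(Q)}.$$
\end{lem}
\begin{proof}
By hyperbolicity, $\sigma_m(\mu-ty)=\sigma_m(\mu)\prod_{i=1}^m(1-t\tau_i)$. Here $\tau_i\geq0$ are the $\mu$-eigenvalues of $y$, and $\sum\tau_i=y\cdot\nabla\sigma_m(\mu)/\sigma_m(\mu)$. Let $0\leq t<Q(\mu)/(y\cdot\nabla\sigma_m(\mu))$. Then $t\sum\tau_i<1$, so the segment from $\mu$ to $\mu-ty$ stays in $\Gamma_m$. Moreover,
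$$\sigma_m(\mu-ty)\geq\sigma_m(\mu)\Big(1-t\sum\tau_i\Big)>R(\mu)\geq R(\mu-ty).\qedhere$$
\end{proof}

We now add $d$ variables. For $L>0$ and $\lambda\in\R^d$, let $\lambda^L=(\lambda,L,\dots,L)\in\R^{2d}$ and
\begin{equation}\label{lift}
\sigma_j^L(\lambda)=L^{-d}\sigma_{j+d}(\lambda^L)=\sum_{i\geq0}\binom diL^{-i}\sigma_{j+i}(\lambda).
\end{equation}
Put
$$R^L=\sum b_l\sigma_l^L,\qquad Q^L=\sigma_m^L-R^L,\qquad D^L=\sum_{i=1}^d\p_i\sigma_m^L.$$
These are linear combinations of the $\sigma_j$. As $L\to\infty$, their coefficients tend to those of $R$, $Q$ and $(d-m+1)\sigma_{m-1}$, respectively. Define
$$\Gamma^L=\{\lambda:\lambda^L\in\Gamma_{m+d}\},\qquad \cC^L=\{\lambda:\lambda^L\in\cC(Q_{[d]})\}.$$
On $\Gamma^L$ we have $D^L>0$ and $R^L\geq0$. By Lemma \ref{cones}, each compact subset of $\cC(Q)$ lies in $\cC^L$ for large $L$, and
\begin{equation}\label{incl}
\cC^L\subset\cC(Q),\qquad \Gamma^L\subset\Gamma_m\cap(-dL,\infty)^d.
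\end{equation}
For the lower bound, delete from $\lambda^L$ all entries except $\lambda_i$ and $d-m$ copies of $L$. The remaining entries have positive sum. Finally, Lemma \ref{garding} applied to $Q_{[d]}$ gives
\begin{equation}\label{margin}
\lambda-\frac{Q^L(\lambda)}{D^L(\lambda)}\,\one\in\ov{\cC^L}\qquad\text{for }\lambda\in\cC^L.
\end{equation}

A lower bound on the eigenvalues allows us to change the metric at a small cost.

\begin{lem}\label{metric}
Let $W$ be elliptic, and let $\Lambda>0$ satisfy $\Lambda\one\in W$. Let $\om,\om_0$ be Hermitian metrics on $\mathbb C^d$ with $(1+\gamma)^{-1}\om_0\leq\om\leq(1+\gamma)\om_0$. If $\beta\geq-C\om$ with $C\geq0$, and $\beta\in\ov W$ with respect to $\om$, then
$$\beta+\gamma(2C+\Lambda)\om_0\in\ov W\quad\text{with respect to }\om_0.$$
\end{lem}
\begin{proof}
Let $\lambda$ and $\lambda'$ be the ordered eigenvalues of $\beta$ for $\om$ and $\om_0$. The min-max principle gives $\lambda_i'\geq\lambda_i/(1+\gamma)-2\gamma C$. So $\lambda'+\gamma(2C+\Lambda)\one$ dominates the convex combination $(\lambda+\gamma\Lambda\one)/(1+\gamma)\in\ov W$.
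\end{proof}

\section{A nonlinear integration by parts inequality}\label{ibp}
We need the following a priori estimate.

\begin{thm}[Sz\'ekelyhidi \cite{Sz}, Theorem 2]\label{Szthm}
Let $F$ be a smooth, symmetric, concave function on a G\r{a}rding cone $\Gamma\subset\R^N$, with positive partial derivatives. Assume that $F\to-\infty$ at $\p\Gamma$ and that $F(s\mu)\to\sup F$ as $s\to\infty$, for each $\mu\in\Gamma$. On a compact K\"ahler manifold of dimension $N$, let $u$ be a smooth solution of
$$F(\alpha+dd^cu)=h,\qquad\alpha+dd^cu\in\Gamma,\qquad\sup u=0.$$
Suppose that, at each point $x$, the set of $\mu\in\Gamma$ with $\mu\geq\lambda(\alpha(x))$ componentwise and $F(\mu)=h(x)$ is bounded. Then a $C^{2,\gamma}$ norm of $u$, for some $\gamma\in(0,1)$, is bounded in terms of the data.
\end{thm}
As in the applications in \cite{Sz}, the bound is uniform along a continuity path on which the hypotheses hold uniformly. Schauder theory then gives all higher estimates.

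In the rest of this section, $(M,\om)$ is a compact connected K\"ahler manifold of dimension $d$, and $Q$ is as in (\ref{Q}). Integrals of functions are taken against $\om^d/\int_M\om^d$. By (\ref{forms}) and integration by parts,
\begin{equation}\label{stokes}
\int_M\sigma_j(\alpha+dd^cu)=\int_M\sigma_j(\alpha)\qquad\text{for all $j$ and all smooth }u.
\end{equation}
The same identity therefore holds for $\sigma_m^L$, $R^L$, $Q^L$ and $D^L$.

\begin{prop}[Nonlinear integration by parts inequality]\label{key}
Let $\alpha\in\cC^L$ on $M$. Let $f>0$ be smooth with $\int_M f=1$. Let $\theta:M\to[0,1]$ be smooth, and assume that $\Sigma=\{\theta=0\}$ has positive measure. For each $\zeta>0$ there is a smooth $\beta\in[\alpha]$ with
$$\beta\in\Gamma^L,\qquad\sigma_m^L(\beta)>e^{-\theta}R^L(\beta)\qquad\text{on }M,$$
such that
\begin{equation}\label{keyineq}
\int_\Sigma\frac{Q^L(\beta)}{D^L(\beta)}f\ \int_MD^L(\alpha)\geq\Big(\int_\Sigma f\Big)^2\Big(\int_MQ^L(\alpha)+\int_M(1-e^{-\theta})R^L(\beta)-\zeta\Big).
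\end{equation}
\end{prop}
The function $\theta$ will be zero except in the proof of Proposition \ref{border}.

\begin{proof}
{\it Step 1: the operator.} Fix $\xi>0$ such that
\begin{equation}\label{xi}
\sigma_m^L(\alpha)>(1+2\xi)R^L(\alpha)\ \text{ on }M,\qquad 2\xi\int_MR^L(\alpha)<\zeta.
\end{equation}
Let $\delta>0$ be small. For $\mu\in\Gamma_{m+d}\subset\R^{2d}$, define $F(\mu)$ to be the unique real $t$ with
$$L^{-d}\sigma_{m+d}(\mu)=(1+\xi)e^{\delta t}L^{-d}R_{[d]}(\mu)+e^t.$$
The right side divided by the left side is a sum of log-convex functions of $(\mu,t)$. It is strictly increasing in $t$ and strictly decreasing in each $\mu_i$, with nonzero derivatives. Hence $F$ is smooth and concave, with positive partial derivatives. Also $F\leq\log(L^{-d}\sigma_{m+d})$, and $F(s\mu)\to\infty$ as $s\to\infty$. So $F$ is as in Theorem \ref{Szthm}.

\smallskip
{\it Step 2: the equation.} For a form $\beta$ on $M$, write $F[\beta]=F(\lambda(\beta)^L)$. Put $h_0=F[\alpha]$ and $h_1=\log f-\theta/\delta$. By (\ref{xi}), $h_0$ is bounded independently of $\delta$. For $0\leq s\leq1$, we seek a function $u$ on $M$ and a constant $b$ with
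\begin{equation}\label{path}
F[\alpha+dd^cu]=(1-s)h_0+sh_1+b,\qquad\alpha+dd^cu\in\Gamma^L.
\end{equation}
For $s=0$ we take $u=0$ and $b=0$. The linearization is elliptic and has no zero order term, so the set of solvable $s$ is open.

To show that it is closed, note that $e^{F[\beta]}\leq\sigma_m^L(\beta)$. Integrating this over $\Sigma$ and using (\ref{stokes}), we bound $b$ above independently of $s$ and $\delta$. So there is $C_*$, independent of $s$ and $\delta$, that bounds above both $b+\log f$ and the right side of (\ref{path}). Take $\delta$ so small that
\begin{equation}\label{delta}
(1+\xi)e^{\delta C_*}\leq1+2\xi.
\end{equation}
For this $\delta$, evaluating (\ref{path}) at a minimum point of $u$ bounds $b$ below.

Let $(\mathbb T,\om_{\mathbb T})$ be a flat complex torus of dimension $d$. We regard (\ref{path}) as an equation on $M\times\mathbb T$, with metric $\om+\om_{\mathbb T}$ and background form $\alpha+L\om_{\mathbb T}$. Consider the polynomial
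$$G=\sigma_{m+d}-(1+2\xi)R_{[d]}.$$
By (\ref{xi}), $\lambda(\alpha)^L$ ranges in a compact subset of $\cC(G)$. On $\cC(G)$, the function $G$ is affine in each variable with positive slope. Thus $G(\mu)\to\infty$ as $|\mu|\to\infty$ with $\mu\geq\lambda(\alpha)^L$, uniformly on $M$. On the other hand, $F(\mu)\leq C_*$ implies $G(\mu)\leq L^de^{C_*}$, by (\ref{delta}). Theorem \ref{Szthm} now applies uniformly in $s$, and (\ref{path}) is solvable for $s=1$.

\smallskip
{\it Step 3: integration.} With $\beta=\alpha+dd^cu$ and $a=e^b$, the equation is
\begin{equation}\label{solved}
\sigma_m^L(\beta)=(1+\xi)(af)^\delta e^{-\theta}R^L(\beta)+afe^{-\theta/\delta}.
\end{equation}
By (\ref{delta}), $(1+\xi)(af)^\delta\leq1+2\xi$. Integrating (\ref{solved}) and using (\ref{stokes}), we get
\begin{equation}\label{alow}
a\geq\int_MQ^L(\alpha)+\int_M(1-e^{-\theta})R^L(\beta)-2\xi\int_MR^L(\alpha).
\end{equation}
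By (\ref{xi}), this bounds $a$ below by a positive constant independent of $\delta$. So for small $\delta$ we also have $(1+\xi)(af)^\delta\geq1$. Then (\ref{solved}) gives $\sigma_m^L(\beta)>e^{-\theta}R^L(\beta)$ on $M$, and $Q^L(\beta)\geq af$ on $\Sigma$. By (\ref{stokes}) and the Cauchy-Schwarz inequality,
$$\int_\Sigma\frac{Q^L(\beta)}{D^L(\beta)}f\ \int_MD^L(\alpha)\geq a\int_\Sigma\frac{f^2}{D^L(\beta)}\int_\Sigma D^L(\beta)\geq a\Big(\int_\Sigma f\Big)^2.$$
Together with (\ref{alow}) and (\ref{xi}), this proves (\ref{keyineq}).
\end{proof}

\section{Currents with a positive margin}\label{cur}
We first say what it means for a current to take values in an elliptic set $W$. Fix $\Lambda>0$ with $\Lambda\one\in W$, and $C\geq0$. Let $\om$ be a smooth semipositive form, and let $T$ be a real $(1,1)$-current.

We write $T\in W_C(\om)$ if the following holds. Take any chart, any smooth compactly supported probability density $\rho$ in it, any $\gamma>0$, and any constant metric $\om_0$ such that $(1+\gamma)^{-1}\om_0<\om<(1+\gamma)\om_0$ on the support of $\rho$. Then the coefficientwise average $\langle T,\rho\rangle$ satisfies
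\begin{equation}\label{weak}
\langle T,\rho\rangle+\gamma(2C+\Lambda)\om_0\in\ov W\quad\text{with respect to }\om_0.
\end{equation}
If $\om>0$, then every continuous form $\beta\in\ov W$ with $\beta\geq-C\om$ has this property, by Lemma \ref{metric} and convexity. The property is preserved when $T$ converges weakly and $\om$ converges uniformly.

For a smooth form $\beta$ on a compact K\"ahler manifold $(M,\om)$, define the {\it margin}
$$g_\beta(x)=\max\{s\in\R:\ \beta-s\om\in\ov W\text{ and }\beta-s\om\geq-C\om\text{ at }x\}.$$
It is a continuous function on $M$.

\begin{lem}[Duality]\label{dual}
Suppose that for every smooth $f>0$ with $\int_Mf=1$ there is a smooth $\beta\in[\alpha]$ with $\beta\geq-C\om$ and $\int_Mg_\beta f\geq\e$. Then there is a current $T=\alpha+dd^cu\geq-C\om$ such that $T-\e\om\in W_C(\om)$.
\end{lem}
\begin{proof}
Let $\mathcal G$ be the set of continuous functions $g$ such that $g\leq g_\beta$ for some smooth $\beta\in[\alpha]$ with $\beta\geq-C\om$. This set is convex. Taking traces in $\beta-g\om\geq-C\om$ shows that $\int_Mg$ is bounded above on $\mathcal G$.

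We claim that the constant $\e$ lies in the weak closure of $\mathcal G$ in the space of distributions. Otherwise the Hahn-Banach theorem gives a smooth $\varphi$ with
$$\sup_{g\in\mathcal G}\int_Mg\varphi<\e\int_M\varphi.$$
Since $\mathcal G$ is stable under subtracting nonnegative functions, $\varphi\geq0$. The strict inequality persists after adding a small positive constant to $\varphi$. Normalizing the resulting function, we contradict the hypothesis.

Thus there is a net $g_i\to\e$, with corresponding forms $\beta_i=\alpha+dd^cu_i\geq-C\om$ and $\sup u_i=0$. By the compactness of normalized quasi-plurisubharmonic functions, a subnet of $u_i$ converges in $L^1$ to some $u$. Then $\alpha+dd^cu-\e\om$ is the weak limit of the forms $\beta_i-g_i\om\in W_C(\om)$.
\end{proof}

We return to $X$ and $P$. Note that
\begin{equation}\label{nef}
[\alpha]\in\ov\cK\quad\Longrightarrow\quad[\alpha+\delta\om]\in\cK\ \text{ for all }\delta>0.
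\end{equation}
Indeed, $[\alpha+\delta\om]$ is the sum of a K\"ahler class and a class in $\cK$ close to $[\alpha]$.

For a subvariety $Z$, fix a resolution $\pi:M\to Z$, obtained by blowing up smooth centers lying over the singular set of $Z$. The manifold $M$ is K\"ahler. We keep the notation $\alpha$ and $\om$ for the pullbacks to $M$. There $\om$ is only semipositive.

\begin{prop}[Currents on subvarieties]\label{sub}
Let $[\alpha]\in\ov\cK$. Let $Z$ be a subvariety of codimension $p<k$ with $I_Z(\alpha)>0$, and let $W=\cC(P_{[-p]})$. Then there are $\e,C>0$ and a quasi-plurisubharmonic function $u$ on $M$ with
$$\alpha+dd^cu-\e\om\in W_C(\om).$$
\end{prop}
\begin{proof}
Put $d=n-p$, $m=k-p$ and $Q=P_{[-p]}$. Choose $\e>0$, and then $\delta\in(0,\e)$, so small that
$$I_Z(\alpha+\delta\om)>2\e(d-m+1)\int_Z\sigma_{m-1}\big((\alpha+\delta\om)|_Z\big)\,\om^d.$$
By (\ref{nef}), there is a smooth $\alpha'\in[\alpha+\delta\om]$ with $\alpha'\in\cC(P)$ on $X$. Fix $L$ so large that the following two conditions hold. First, at every point of $X$, the eigenvalues of $\alpha'$ together with $2d$ copies of $L$ lie in $\cC(P_{[2d]})$. Second,
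\begin{equation}\label{ratio}
\int_ZQ^L(\alpha'|_Z)\,\om^d>2\e\int_ZD^L(\alpha'|_Z)\,\om^d.
\end{equation}

Let $\tilde\om$ be a K\"ahler form on $M$. For $t>0$, put
$$\om_t=\om+t\tilde\om,\qquad\alpha_t=\alpha'+Lt\tilde\om\qquad\text{on }M.$$
We claim that $\alpha_t\in\cC^L$ with respect to $\om_t$. To see this, equip $T_{\pi(x)}X\oplus T_xM\oplus\mathbb C^d$ with the metric $\om\oplus t\tilde\om\oplus I$. By the first condition, the form $\alpha'\oplus Lt\tilde\om\oplus LI$ lies in $\cC(P_{[2d]})$. Restrict it to the sum of the graph of $d\pi$ and $\mathbb C^d$, which has codimension $n$. By Lemma \ref{cones} (ii), we obtain $\lambda(\alpha_t)^L\in\cC(P_{[2d-n]})$. The polynomial $Q_{[d]}$ is obtained from $P_{[2d-n]}$ by dropping some of the subtracted terms, so the claim follows.

The integrals in (\ref{ratio}) are linear combinations of intersection numbers. So (\ref{ratio}) holds for $(M,\alpha_t,\om_t)$ when $t$ is small. Set $C=dL$, and apply Proposition \ref{key} with $\theta=0$ and small $\zeta$. For every density $f$, it gives $\beta\in[\alpha_t]$ with $\beta\in\cC^L$. By (\ref{incl}) and (\ref{margin}), we have $\beta\geq-C\om_t$ and $g_\beta\geq Q^L(\beta)/D^L(\beta)$. Hence (\ref{keyineq}) gives $\int_Mg_\beta f\geq2\e$.

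By Lemma \ref{dual}, there is $u_t$ with $\sup u_t=0$ and
$$\alpha_t+dd^cu_t\geq-C\om_t,\qquad\alpha_t+dd^cu_t-2\e\om_t\in W_C(\om_t).$$
Since $L$ does not depend on $t$, a sequence $u_t$ with $t\to0$ converges in $L^1$ to a quasi-plurisubharmonic function $u_0$. It satisfies $\alpha'+dd^cu_0-2\e\om\in W_C(\om)$. As $\alpha'-\delta\om\in[\alpha]$, the proposition follows with margin $2\e-\delta$.
\end{proof}

In Theorem \ref{thmQ} we have $I_X(\chi)=0$, so Proposition \ref{sub} does not apply to $X$. We can still obtain a margin in the larger set $U(P)$. To do so, we weaken the lower order terms where $f$ is small. A related device, a slightly negative right hand side, appears in \cite{Chen}.

\begin{prop}[The case of zero volume]\label{border}
Assume that $k\geq2$, that some $c_l$ is positive, and that $[\chi]\in\ov\cK$. Let $W=U(P)$. Then there are $\e,C>0$ and a quasi-plurisubharmonic function $u$ on $X$ with $\chi+dd^cu-\e\om\in W_C(\om)$.
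\end{prop}
\begin{proof}
We use the notation of Sections \ref{hyp} and \ref{ibp} with $M=X$ and $Q=P$. Fix $\Lambda>0$ with $\Lambda\one\in\cC(P)$. Choose $A>0$ such that, for $0\leq\delta\leq1$,
$$4\int_X\sigma_1(\chi+\delta\om)<A,\qquad(n-k+1)\int_X\sigma_{k-1}(\chi+\delta\om)<A.$$
Let $\mathcal Y$ be the closure of $\{\lambda\in\cC(\sigma_k-R/e):\sigma_1(\lambda)\leq A\}$. It is compact, because $|\lambda|\leq\sigma_1(\lambda)$ on $\Gamma_2$. By Lemma \ref{cones} (v), $\mathcal Y\subset\Gamma_k$, and there is $r_0>0$ such that
$$R\geq2r_0\ \text{ on }\mathcal Y,\qquad\lambda-r_0\one\in U(P)\ \text{ for }\lambda\in\mathcal Y\cap\ov{\cC(P)}.$$
Put
$$\tau=\min\Big\{\frac14,\frac{r_0}{128A\Lambda}\Big\},\qquad2\e=\min\Big\{1,\frac{r_0\tau}4,\frac{r_0}{64A}\Big\}.$$
By (\ref{nef}), there is a smooth $\alpha\in[\chi+\e\om]$ with $\alpha\in\cC(P)$. Fix $L$ so large that $\alpha\in\cC^L$ and $\int_XD^L(\alpha)\leq A$, and such that $R^L\geq r_0$ and $\lambda_i-r_0\geq-nL$ on $\mathcal Y$. Set $C=nL$.

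By Lemma \ref{dual}, it suffices to find, for each density $f$, a smooth $\beta\in[\alpha]$ with $\beta\geq-C\om$ and $\int_Xg_\beta f\geq2\e$. Observe that every $k$-positive $\beta\in[\alpha]$ satisfies $\sigma_1(\beta)\leq A$ on a set of measure at least $3/4$.

\smallskip
{\it Case 1: $\{f>\tau\}$ has measure at least $1/2$.} Take $\beta=\alpha$. Then $g_\beta\geq0$ everywhere, and $g_\beta\geq r_0$ where $\sigma_1(\beta)\leq A$. Hence $\int_Xg_\beta f\geq r_0\tau/4\geq 2\e$.

\smallskip
{\it Case 2: $\{f\leq\tau\}$ has measure greater than $1/2$.} Choose $\theta$ equal to $1$ on $\{f\leq\tau\}$ and to $0$ on $\{f\geq2\tau\}$. Then $\int_{X\setminus\Sigma}f\leq2\tau\leq1/2$. Let $\beta$ be given by Proposition \ref{key}. By (\ref{incl}), applied to $\sigma_k-R/e$, we have $\beta\in\cC(\sigma_k-R/e)$ and $\beta\geq-C\om$.

On a set of measure at least $1/4$ we have both $\theta=1$ and $\beta\in\mathcal Y$. So, for small $\zeta$, the last factor in (\ref{keyineq}) is at least
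$$(1-e^{-1})r_0/4-\zeta\geq r_0/8.$$
On $\Sigma$ we have $\beta\in\cC^L$, and thus $g_\beta\geq Q^L(\beta)/D^L(\beta)$ by (\ref{margin}). Everywhere, $g_\beta\geq-\Lambda$ by Lemma \ref{cones} (i). Therefore
$$\int_Xg_\beta f\geq\frac{r_0}{32A}-2\tau\Lambda\geq\frac{r_0}{64A}\geq2\e.\qedhere$$
\end{proof}

\section{Regularization and gluing}\label{glue}
In this section, we regularize the currents of Section \ref{cur} away from an analytic set.

\begin{prop}\label{reg}
Let $Z$ be a subvariety of dimension $d\geq1$, with resolution $\pi:M\to Z$. Let $S\subsetneq Z$ be an analytic set containing the singular set of $Z$. Let $W\subset\R^d$ be elliptic. Suppose that $u$ is quasi-plurisubharmonic on $M$ and that
$$\alpha+dd^cu-\e\om\in W_C(\om)\quad\text{for some }\e,C>0.$$
Then there is an analytic set $E$, with $S\subset E\subsetneq Z$, that has the following property.

Let $\eta\geq0$, and let $K\subset Z\setminus E$ be compact. Let $v\in C^\infty(X)$ satisfy $(\alpha+\eta\om+dd^cv)|_{Z\setminus S}\in W$ near $E$. Then there is $w\in C^\infty(Z\setminus S)$, equal to $v$ near $S$, such that
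$$\alpha+\eta\om+dd^cw\in W\ \text{ on }Z\setminus S,\qquad\alpha+dd^cw-\frac\e4\om\in W\ \text{ on }K.$$
\end{prop}
\begin{proof}
{\it Step 1: preparation.} There are a K\"ahler form $\tilde\om$ on $M$, constants $c,N>0$, and a function $\psi\leq0$ with logarithmic poles exactly along $\pi^{-1}(S)$ and smooth elsewhere, such that
\begin{equation}\label{psi}
\om+dd^c\psi\geq\tilde\om,\qquad\om\geq ce^{N\psi}\tilde\om.
\end{equation}
Indeed, $\om+\e_0dd^c\log|s|^2$ dominates a K\"ahler form, where $s$ defines a suitable effective exceptional divisor and $\e_0$ is small. We average $\e_0\log|s|^2$ with the pullback of an $\om$-plurisubharmonic function having logarithmic poles along $S$; see \cite[Section 2]{DP}. The second inequality follows from the Nullstellensatz, since $d\pi$ is injective off $\pi^{-1}(S)$. If $S$ is empty, we take $\psi=0$.

We may assume $u\leq0$. Take finitely many charts $z^i$, each defined near $\{|z^i|\leq3\}$, such that the balls $\{|z^i|<1\}$ cover $M$. For small $r>0$, let $u_i=u*\rho_r$ be the convolution in the $i$-th chart with a standard radial mollifier supported in the ball of radius $r$. Put $\ell=\log(1/r)$. Fix $a>0$ with $a\,dd^c|z^i|^2\leq\frac\e2\tilde\om$ for all $i$, and define
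$$w_i=u_i+\frac\e2\psi-a|z^i|^2\qquad\text{on }\{|z^i|\leq2\}.$$
All three terms are nonpositive. Below, $r$ is sufficiently small and the constants do not depend on $r$.

\smallskip
{\it Step 2: the local functions are subsolutions.} Suppose that $\psi(x)\geq-\ell/(2N)$. By (\ref{psi}), $\om(x)\geq cr^{1/2}\tilde\om(x)$. So, on the coordinate ball $B(x,r)$, the forms $\om$ and $\alpha$ differ from their values at $x$ by $O(r^{1/2})\om(x)$. Applying (\ref{weak}) with $\om_0=\om(x)$, we get
$$\alpha+dd^cu_i-(\e-O(r^{1/2}))\om\in\ov W\quad\text{at }x.$$
By (\ref{psi}) and the choice of $a$, we have $dd^c(w_i-u_i)\geq-\frac\e2\om$. Hence
\begin{equation}\label{local}
\alpha+dd^cw_i-\frac\e4\om\in W\qquad\text{where }\psi\geq-\frac\ell{2N}.
\end{equation}

\smallskip
{\it Step 3: comparison of two charts.} We claim that, where $|z^i|\leq2$ and $|z^j|\leq2$,
\begin{equation}\label{compare}
|u_i-u_j|\leq C_1(1+|u_i|)/\ell.
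\end{equation}
Fix $J\geq2$ such that, at all such points $x$, the balls in the two charts satisfy
$$B^i(x,r/J)\subset B^j(x,r)\subset B^i(x,Jr).$$
In the $i$-th chart, add a fixed smooth function to $u$ to obtain a plurisubharmonic function $\hat u\leq0$. Let $\Phi(s)$ be its maximum on $\ov{B^i(x,s)}$. The function $\Phi$ is nonpositive, nondecreasing and convex in $\log s$ for $s\leq1/2$. Comparing its slopes on $[r/J,Jr]$ and on $[Jr,1/2]$, we find
$$\Phi(Jr)-\Phi(r/J)\leq C|\Phi(Jr)|/\ell\leq C|\hat u*\rho_r(x)|/\ell.$$
Next, choose $y\in\ov{B^i(x,r/2)}$ with $\hat u(y)=\Phi(r/2)$. The function $\Phi(2r)-\hat u$ is nonnegative and superharmonic on $B^i(y,3r/2)\supset B^i(x,r)$. The mean value inequality at $y$ gives
$$0\leq\Phi(2r)-\hat u*\rho_r(x)\leq C\big(\Phi(2r)-\Phi(r/2)\big).$$
It follows that
$$\Big|\sup_{B^i(x,s)}u-u_i(x)\Big|\leq C(1+|u_i(x)|)/\ell\qquad\text{for }r/J\leq s\leq Jr.$$
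The same estimate holds in the $j$-th chart. The inclusions of balls now give $|u_i-u_j|\leq C(1+|u_i|+|u_j|)/\ell$, which implies (\ref{compare}) for small $r$.

Fix $\kappa>0$ with $\kappa\leq\e/(8N)$ and $3C_1\kappa\leq a$. Suppose that $w_i(x)\geq-2\kappa\ell$. Then $\psi(x)\geq-\ell/(2N)$, so (\ref{local}) holds at $x$. Also $|u_i(x)|\leq2\kappa\ell$, so the right side of (\ref{compare}) is at most $a$. Consequently,
\begin{equation}\label{edge}
w_i(x)\geq-2\kappa\ell,\quad|z^i(x)|=2,\quad|z^j(x)|<1\quad\Longrightarrow\quad w_j(x)\geq w_i(x)+2a.
\end{equation}

\smallskip
{\it Step 4: gluing.} Let $\nu(x)=\lim_{r\to0}u_i(x)/\log r$ be the Lelong number of $u$. By Siu's theorem \cite{Siu}, $\{\nu\geq\kappa/2\}$ is a proper analytic subset of $M$. Hence
$$E=S\cup\pi(\{\nu\geq\kappa/2\})$$
is a proper analytic subset of $Z$. It does not depend on $\eta$, $K$ or $v$.

Choose open neighborhoods $O'\Subset O$ of $\pi^{-1}(E)$, disjoint from $\pi^{-1}(K)$, such that the hypothesis on $v$ holds on $O\setminus\pi^{-1}(S)$. The continuous functions
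$$\frac{\hat u*\rho_r-\hat u*\rho_{1/2}}{\log(2r)}$$
decrease to $\nu$ as $r\downarrow0$, by convexity in $\log r$. On the compact set $M\setminus O'$, we have $\nu<\kappa/2$ and $\psi$ is bounded. By Dini's argument, for small $r$,
\begin{equation}\label{outside}
w_i\geq-\tfrac23\kappa\ell\qquad\text{on }\{|z^i|\leq2\}\setminus O'.
\end{equation}

Consider the functions $w_i$ on $\{|z^i|<2\}$, together with $v-\kappa\ell$ on $O$. By (\ref{outside}) and the boundedness of $v$, at each point of $M$ one of them is at least $-\frac32\kappa\ell$. By this fact, (\ref{edge}) and (\ref{outside}), near each boundary point of its domain each function lies more than $a$ below another one.

We may therefore form their regularized maximum $\tilde w$ \cite[Chapter I, Section 5.E]{De}, with a parameter so small that entries more than $a/2$ below the maximum have no effect. The result is smooth on $M$. Near $\pi^{-1}(S)$ it equals $v-\kappa\ell$, since there the $w_i$ tend to $-\infty$.

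At each point, $dd^c\tilde w$ is a convex combination of the Hessians of the contributing entries, plus a semipositive form. Every contributing $w_i$ is at least $-2\kappa\ell$, and so it satisfies (\ref{local}). The entry $v-\kappa\ell$ does not contribute over $K$. Since $W$ is elliptic, $w=\tilde w+\kappa\ell$ has the required properties.
\end{proof}

\section{Proofs of the main results}\label{proofs}
We begin with the induction on subvarieties.

\begin{prop}\label{nbhd}
Let $[\alpha]\in\ov\cK$, and let $Y\subset X$ be a closed analytic set. Assume that $I_V(\alpha)>0$ for every subvariety $V\subset Y$ of codimension less than $k$ in $X$. Then there is $v\in C^\infty(X)$ with $\alpha+dd^cv\in\cC(P)$ near $Y$.
\end{prop}
\begin{proof}
We argue by induction on $d=\dim Y$, starting with the empty set. Put $p=n-d$. Let $S$ be the union of the singular set of $Y$ and the components of dimension less than $d$. We first find $v_1\in C^\infty(X)$ with
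\begin{equation}\label{v1}
\alpha+dd^cv_1\in\cC(P)\ \text{ on }S,\qquad(\alpha+dd^cv_1)|_{Y\setminus S}\in\cC(P_{[-p]}).
\end{equation}

If $p\geq k$, the second condition is empty, and we apply the induction hypothesis to $S$.

Suppose that $p<k$, and let $Z_j$ be the components of dimension $d$. Apply Propositions \ref{sub} and \ref{reg} to $Z_j$ and $S\cap Z_j$, obtaining analytic sets $E_j\subsetneq Z_j$. By induction, there is $v_0\in C^\infty(X)$ with $\alpha+dd^cv_0\in\cC(P)$ near $S\cup\bigcup_jE_j$. By Lemma \ref{cones} (ii), we can use $v_0$ in Proposition \ref{reg} with $\eta=0$. This gives a smooth function $w$ on $Y\setminus S$, equal to $v_0$ near $S$, with $\alpha+dd^cw\in\cC(P_{[-p]})$. Extend $w-v_0$ to a smooth function on $X$ that vanishes near $S$, and add $v_0$. The sum $v_1$ satisfies (\ref{v1}).

Now take a finite partition of unity $\vartheta_j$, and generators $f_{j\mu}$ of the ideal of $Y$ near the support of $\vartheta_j$. Put
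$$q=\sum_{j,\mu}\vartheta_j|f_{j\mu}|^2.$$
At points of $Y$ we have $dd^cq\geq0$, and at points of $Y\setminus S$ its kernel is $TY$. By (\ref{v1}), Lemma \ref{cones} (iii) and the compactness of $Y$, for large $s$ we have $\alpha+dd^c(v_1+sq)\in\cC(P)$ at every point of $Y$. The same then holds near $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmN}]
By Lemma \ref{cones} (ii), every $I_V$ is positive on $\cK$, and hence nonnegative on $\ov\cK$. So a class in $\cK$ has no null subvariety. Conversely, if $[\alpha]\in\ov\cK$ has none, then Proposition \ref{nbhd} with $Y=X$ gives $[\alpha]\in\cK$.

For the finiteness, we prove by induction on $\dim Z$ that the null subvarieties contained in a subvariety $Z$ are covered by finitely many null subvarieties. This is clear if $Z$ has codimension at least $k$, or if $Z$ is null. Otherwise $I_Z(\alpha)>0$. Let $\e$ and $E\subsetneq Z$ be given by Propositions \ref{sub} and \ref{reg}, with $S$ the singular set of $Z$. It suffices to show that every null subvariety in $Z$ lies in $E$, since we can then apply the induction hypothesis to the components of $E$.

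Let $V\subset Z$ have codimension $p<k$ in $X$, with $V\not\subset E$. Fix a compact set $K\subset V\setminus E$ of positive volume in $V$. For $\eta>0$, (\ref{nef}) gives $v$ with $\alpha+\eta\om+dd^cv\in\cC(P)$ on $X$. Let $w$ be given by Proposition \ref{reg}. Since $w=v$ near $S$, it extends smoothly to $X$. By Lemma \ref{cones} (ii) and (iv), the function
$$P_{[-p]}\big((\alpha+\eta\om+dd^cw)|_V\big)$$
is positive almost everywhere on $V$, and at least $(\e/4)^{k-p}$ almost everywhere on $K$. Thus
$$I_V(\alpha+\eta\om)\geq(\e/4)^{k-p}\int_K\om^{n-p}.$$
Letting $\eta\to0$, we see that $V$ is not null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmH}]
Take $P=\sigma_k$. The equivalence of (i) and (ii) is in \cite{DK, Sz}. Lemma \ref{cones} (ii) shows that (i) implies (iii).

Assume (iii). The set of $t\geq0$ with $[\alpha+t\om]\in\cK$ contains all large $t$ and is open in $[0,\infty)$. By Theorem \ref{thmN}, it is also closed. Hence it contains $0$, which is (i).
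\end{proof}

\begin{proof}[Proof of Theorem \ref{thmQ}]
Write $P=\sigma_k-R$. A $k$-positive solution of $P=0$ lies in $\ov{\cC(P)}$, so (i) implies (ii) by Lemma \ref{cones} (v). By interlacing, a form in $U(P)$ restricts on each hyperplane to a form in $\cC(P_{[-1]})$. So (ii) implies (iii) by Lemma \ref{cones} (ii).

Assume (iii). Since $\chi$ is $k$-positive, every intersection number occurring in (\ref{IV}) for $\chi$ is positive. For $s>1$ and $V$ of codimension $0\leq p<k$, it follows that
$$I_V(s\chi)>s^{k-p-1}I_V(\chi)\geq0.$$
For large $s$ we have $s\chi\in\cC(P)$. By Theorem \ref{thmN} and connectedness, $s[\chi]\in\cK$ for all $s>1$. Hence $[\chi]\in\ov\cK$.

Apply Proposition \ref{border}, and then Proposition \ref{reg} with $Z=X$, $S=\emptyset$ and $W=U(P)$. We obtain a proper analytic set $E\subset X$. By (iii) and Proposition \ref{nbhd}, there is $v$ with $\chi+dd^cv\in\cC(P)\subset U(P)$ near $E$. Proposition \ref{reg}, with $\eta=0$, now gives a smooth $w$ with $\chi+dd^cw\in U(P)$ on $X$. This is (ii).

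It remains to deduce (i) from (ii). For a single lower order term this is \cite[Corollary 3]{Sz}, and we follow the continuity path used there. We may assume $\chi\in U(P)$. Using the normalized volume, consider for $0\leq t\leq1$ the equation
$$-\frac{tR+1-t}{\sigma_k}(\chi+dd^cu)=-a_t,$$
where $a_t$ is an unknown constant. These operators are as in Theorem \ref{Szthm}. The equation is solvable for $t=0$ by \cite{DK, Sz}, and the set of solvable $t$ is open. By (\ref{stokes}) and $I_X(\chi)=0$,
$$a_t=t+(1-t)\Big(\int_X\sigma_k(\chi)\Big)^{-1}.$$
As the $i$-th eigenvalue of $\chi$ is increased to infinity, $(tR+1-t)/\sigma_k$ decreases to $t\,\p_iR/\p_i\sigma_k$. Since $\chi\in U(P)$, this limit is less than $a_t$, uniformly on $X\times[0,1]$. So Theorem \ref{Szthm} applies uniformly in $t$. At $t=1$ we have $a_1=1$, and the solution satisfies $P(\chi+dd^cu)=0$.
\end{proof}

\begin{thebibliography}{99}
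\bibitem{BK} B{\l}ocki, Z.; Ko{\l}odziej, S. On regularization of plurisubharmonic functions on manifolds. {\it Proc. Amer. Math. Soc.} {\bf 135} (2007).
\bibitem{CNS} Caffarelli, L.; Nirenberg, L.; Spruck, J. The Dirichlet problem for nonlinear second order elliptic equations, III. {\it Acta Math.} {\bf 155} (1985).
\bibitem{Chen} Chen, G. The J-equation and the supercritical deformed Hermitian-Yang-Mills equation. {\it Invent. Math.} {\bf 225} (2021).
\bibitem{CNX} Chen, G.; Nie, S.; Xu, Y. Preprint on a numerical criterion for complex Hessian type equations on projective manifolds, 2026 (quoted from memory).
\bibitem{Chi} Chiose, I. The K\"ahler rank of compact complex manifolds. {\it J. Geom. Anal.} {\bf 26} (2016).
\bibitem{CS} Collins, T.; Sz\'ekelyhidi, G. Convergence of the $J$-flow on toric manifolds. {\it J. Differential Geom.} {\bf 107} (2017).
\bibitem{CT} Collins, T.; Tosatti, V. K\"ahler currents and null loci. {\it Invent. Math.} {\bf 202} (2015).
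\bibitem{DaP} Datar, V.; Pingali, V. A numerical criterion for generalised Monge-Amp\`ere equations on projective manifolds. {\it Geom. Funct. Anal.} {\bf 31} (2021).
\bibitem{De} Demailly, J.-P. {\it Complex analytic and differential geometry.} Online book, 2012.
\bibitem{DP} Demailly, J.-P.; P\u{a}un, M. Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold. {\it Ann. of Math.} {\bf 159} (2004).
\bibitem{DK} Dinew, S.; Ko{\l}odziej, S. Liouville and Calabi-Yau type theorems for complex Hessian equations. {\it Amer. J. Math.} {\bf 139} (2017).
\bibitem{FM} Fang, H.; Ma, B. On a fully nonlinear elliptic equation with differential forms. {\it Adv. Math.} {\bf 454} (2024).
\bibitem{Ga} G\r{a}rding, L. An inequality for hyperbolic polynomials. {\it J. Math. Mech.} {\bf 8} (1959).
\bibitem{HMW} Hou, Z.; Ma, X.-N.; Wu, D. A second order estimate for complex Hessian equations on a compact K\"ahler manifold. {\it Math. Res. Lett.} {\bf 17} (2010).
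\bibitem{La} Lamari, A. Courants k\"ahl\'eriens et surfaces compactes. {\it Ann. Inst. Fourier} {\bf 49} (1999).
\bibitem{Le} Le, N. Q. A spectral characterization and an approximation scheme for the Hessian eigenvalue. {\it Rev. Mat. Iberoam.} {\bf 38} (2022).
\bibitem{LS} Lejmi, M.; Sz\'ekelyhidi, G. The J-flow and stability. {\it Adv. Math.} {\bf 274} (2015).
\bibitem{Mu} Murakami, R. Numerical criteria on the complex Hessian quotient equations with the Calabi symmetry. Preprint, 2024.
\bibitem{Po} Popovici, D. Sufficient bigness criterion for differences of two nef classes. {\it Math. Ann.} {\bf 364} (2016).
\bibitem{Siu} Siu, Y.-T. Analyticity of sets associated to Lelong numbers and the extension of closed positive currents. {\it Invent. Math.} {\bf 27} (1974).
\bibitem{Song} Song, J. Nakai-Moishezon criterions for complex Hessian equations. arXiv:2012.07956.
\bibitem{Sp} Spruck, J. Geometric aspects of the theory of fully nonlinear elliptic equations. In {\it Global theory of minimal surfaces}, Clay Math. Proc. {\bf 2}, 2005.
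\bibitem{Sz} Sz\'ekelyhidi, G. Fully non-linear elliptic equations on compact Hermitian manifolds. {\it J. Differential Geom.} {\bf 109} (2018).
\end{thebibliography}

\end{document}
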